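# The transition to chaos in noisy random neural networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete-time Sompolinsky–Crisanti–Sommers network with one fixed Gaussian weight matrix, arbitrary leak and additive noise. Time goes to infinity before the number of neurons does. For gain $g\le1$ all Lyapunov exponents are negative. For every $g>1$ and all sufficiently small positive noise, a positive fraction of them are positive. Without leak we determine the top exponent and the limiting Lyapunov spectrum for all parameters. The proofs rest on two further theorems, valid at every gain and every positive noise level: Gaussian mean-field theory describes the network at arbitrarily late times, from every bounded initial state, and the long-time and large-size limits of the Lyapunov spectrum commute.

## 1. Introduction

### 1.1 The model

Let $\phi=\tanh$. Fix a leak $\gamma\in[0,1)$, a gain $g>0$ and a noise level $\sigma>0$, and put $\beta=(1-\gamma)g$. The network is
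$$x_{t+1}=\gamma x_t+J\phi(x_t)+\sigma\xi_{t+1},\qquad x_t\in\mathbb R^N.\tag{1}$$
The $\xi_t$ are independent standard Gaussian vectors. The matrix $J$ is $\beta/\sqrt N$ times the $N\times N$ corner of an infinite array of independent standard Gaussians.

This is the Euler scheme, with step $1-\gamma$ and added noise, for the network of Sompolinsky, Crisanti and Sommers [SCS]. It is also the model of Faugeras and MacLaurin [FM], with independent centred weights, zero thresholds and an odd sigmoid.

"Almost surely" refers to the array, while $\mathbb P$ and $\mathbb E$ are taken with $J$ fixed. On $\mathbb R^N$ we use $\langle x,y\rangle=N^{-1}\sum x_iy_i$ and its norm $\|x\|$. For matrices, $\|\cdot\|$ is the operator norm. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable and for the normalized Hilbert–Schmidt norm of a matrix. The letter $Z$ denotes a standard Gaussian variable.

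Given $J$, the chain (1) has a positive transition density and drifts towards a ball. It therefore has a unique invariant law $\pi_J$ and is ergodic. Put
$$D_t=\operatorname{diag}\phi'(x_t),\qquad U_{s,t}=(\gamma+JD_{t-1})\cdots(\gamma+JD_s).$$
The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_N$ of the stationary chain are defined by
$$\lambda_1+\dots+\lambda_k=\lim_{T\to\infty}\frac1T\log\|\wedge^kU_{0,T}\|=\inf_T\frac1T\,\mathbb E\log\|\wedge^kU_{0,T}\|.$$

### 1.2 Previous results

The paper [SCS] predicted a transition to chaos at $g=1$, with a number of positive exponents proportional to $N$, and asked for the distribution of the exponents. Molgedey, Schuchhardt and Schuster [MSS] predicted the top exponent of (1) for $\gamma=0$. Engelken, Wolf and Abbott [EWA] computed the spectrum numerically.

Recently Clark [Cl] and Wang and Dai [WD] derived mean-field equations for the whole spectrum of the noiseless network. Both derivations explicitly assume an exchange of limits. The second also lists as an assumption that the stationary network may be replaced by its mean-field law.

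The rigorous mean-field theory treats bounded time intervals and initial states independent of $J$. It includes large deviation principles [BG, MS, FM, CT], universality and quantitative propagation of chaos [AH, To], and limiting singular value laws for Jacobians of fixed depth [Ya].

Such results cannot decide the sign of $\lambda_1$, for two reasons. The law $\pi_J$ depends on $J$ and could be carried by rare traps that no bounded-time analysis sees. Also, expansion over bounded times could cancel when the products are concatenated. The elementary estimate $\|J\|\to2\beta$ gives $\lambda_1<0$ for $g<1/2$. I know of no earlier proof that large networks of this type have $\lambda_1>0$ for any parameters.

### 1.3 New results

**Theorem 1 (transition to extensive chaos).** Fix $\gamma\in[0,1)$.

(a) For all $g,\sigma>0$, almost surely
$$\limsup_N\lambda_1\le\log\big(\gamma+\beta\|\phi'(\sigma Z)\|_2\big).$$
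In particular $\limsup_N\lambda_1<0$ whenever $g\le1$.

(b) For every $g>1$ there are $\sigma_0,c>0$ with the following property. For each $\sigma\in(0,\sigma_0]$ there is $p>0$ such that, almost surely, $\lambda_{\lceil pN\rceil}\ge c$ for all large $N$.

**Theorem 2 (exact solution without leak).** Let $\gamma=0$. Let $q$ be the unique positive solution of $q=\sigma^2+g^2\mathbb E\phi(\sqrt qZ)^2$, and put $d=\phi'(\sqrt qZ)$. Almost surely,
$$\lambda_1\to\tfrac12\log\big(g^2\,\mathbb Ed^2\big),$$
and for every $p\in(0,1)$,
$$\lambda_{\lceil pN\rceil}\to\tfrac12\log(g^2pr),\qquad\text{where $r>0$ solves}\quad\mathbb E\frac{d^2}{r+d^2}=p.$$

The first formula is the prediction of [MSS]. It is strictly decreasing in $\sigma$, so for each $g>1$ a single critical noise level separates extensive chaos from stability. The second is the spectrum that Newman's theory [Ne] gives when $J$ is redrawn at every step. Here $J$ is fixed and also generates the $D_t$.

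Let $\mathcal S$ be the set of bounded covariance kernels $K$ on $\mathbb Z$, with nonnegative entries, whose centred Gaussian process $X$ solves the mean-field equation
$$\mathbb E(X_{t+1}-\gamma X_t)(X_{s+1}-\gamma X_s)=\sigma^2\delta_{ts}+\beta^2\,\mathbb E\phi(X_t)\phi(X_s).\tag{2}$$

**Theorem 3 (mean-field theory at infinite time).** For all $\gamma,g,\sigma$, almost surely the following hold for every $R$.

(a) There are $C,c>0$ such that, for all $t$,
$$\limsup_N\ \sup_{\|x_0\|\le R}\ \sup_{s\ge t}\big\|\mathbb E[x_s\mid x_0]\big\|\le Ce^{-ct}.$$
In particular $\|\int x\,d\pi_J\|\to0$.

(b) Let $t_N\to\infty$ at any speed, and let either $\|x_0\|\le R$ or $x_0\sim\pi_J$. For every $T$, in probability,
$$\inf_{K\in\mathcal S}\mathcal W_2\Big(\frac1N\sum_i\delta_{(x_{t_N+t,i})_{0\le t\le T}},\ \mathcal N\big(0,K|_{[0,T]}\big)\Big)\to0.$$

Here $\mathcal W_2$ is the Wasserstein distance, and $x_0$ may depend on $J$ in any way. Part (a) says that there is no spin-glass order at any positive noise level, as physicists have argued for asymmetric couplings [CS].

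**Theorem 4 (the limits commute).** For all $\gamma,g,\sigma$ there is $C$ such that, almost surely, for all $p\in(0,1]$ and $T\ge1$, with $k=\lceil pN\rceil$,
$$\limsup_N\Big|\frac1k\sum_{i\le k}\lambda_i-\frac1{kT}\,\mathbb E\log\|\wedge^kU_{0,T}\|\Big|\le\frac{C\log(e/p)}T.$$

**Scope.** The proofs use $\sigma>0$, discrete time and independent weights. For $\gamma>0$ I do not prove that $\mathcal S$ is a single point. Whenever it is, formula (20) below identifies the limiting spectrum.

**The main idea.** The annealed Gaussian density behind the large deviation principles of [MS, FM] shows that any long-time limit has finite entropy relative to a Gaussian law. Hence only its recurrent part can be non-Gaussian. We restart an auxiliary network on that recurrent part. By recurrence, its initial state can be read off from its future, and this improves "finite entropy" to "zero entropy".

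## 2. Preliminaries

Almost surely $\|J\|\le3\beta$ for large $N$, and we assume this throughout. Then
$$\|x_t\|\le\gamma^t\|x_0\|+3g+\|z_t\|,\tag{3}$$
where $z_t$ has independent centred Gaussian coordinates of variance at most $\sigma^2/(1-\gamma^2)$. For the stationary chain the first term is absent.

Put $\phi_v(a)=\mathbb E\phi(a+\sqrt vZ)$. This function is odd, with $0<\phi_v'\le1$ and $|\phi_v''|\le1$. For a centred Gaussian pair with variances $v,v'$ and covariance $b$, Mehler's formula reads
$$\operatorname{Cov}\big(\phi(a+Y),\phi(a'+Y')\big)=\sum_{k\ge1}\frac{b^k}{k!}\phi_v^{(k)}(a)\phi_{v'}^{(k)}(a').\tag{4}$$
This is increasing in $b$, since its derivative is $\mathbb E\phi'(a+Y)\phi'(a'+Y')$.

For kernels in time, $\le$ is the entrywise order, $\preceq$ the positive semidefinite order, and $\circ$ the entrywise product. Put
$$(\mathcal Ru)_t=\sum_{j\ge0}\gamma^ju_{t-1-j},\qquad e_s(t)=\gamma^{t-s}1_{t\ge s},$$
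so that $\mathcal R\mathcal R^\top=\sum_se_s\otimes e_s$.

**Lemma 5.** For every noncommutative polynomial $P$, almost surely,
$$\sup_B\big|N^{-1}\operatorname{tr}P(J,J^\top,B)-\tau P(\beta\mathsf c,\beta\mathsf c^*,B)\big|\to0.$$
The supremum is over tuples of diagonal matrices with entries in $[0,1]$, and $\mathsf c$ is a circular element free from $B$.

*Proof.* For deterministic $B$ this is Voiculescu's asymptotic freeness [AGZ, §5.4]. On $\{\|J\|\le3\beta\}$ the normalized trace is $CN^{-1/2}$-Lipschitz in $J$ for the Frobenius norm. A deviation of fixed size on this set therefore has probability at most $e^{-cN^2}$. Take a union bound over an entrywise net of $e^{O(N)}$ tuples. ∎

**Lemma 6.** Fix $d_->0$. There is $C$ such that for every $\ell$ there is $\delta>0$ for which the following holds almost surely for large $N$. If $1\le n\le\ell$, $d_j\in[d_-,1]$, and the $B_j$ are diagonal with entries in $[0,1]$ and $\|B_j-d_j\|_2\le\delta$, then
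$$\|(\gamma+JB_n)\cdots(\gamma+JB_1)\|\le Cn^3\prod_j(\gamma+\beta d_j).$$

*Proof.* Bai and Yin [BY] proved $\limsup\|J^j\|\le(j+1)\beta^j$. So a product of at most $n$ factors $\gamma+d_jJ$ has norm at most $(n+2)\prod(\gamma+\beta d_j)$.

Fix $j\ge1$ and $\varepsilon>0$. We have $N^{-1}\operatorname{tr}J^j\to0$, and the law of $J$ is invariant under orthogonal conjugation. By concentration on $SO(N)$, for fixed unit vectors $u,w$ the event
$$|\langle u,J^jw\rangle|>\varepsilon/2,\qquad\|J\|\le3\beta,\qquad|N^{-1}\operatorname{tr}J^j|\le\varepsilon/4$$
has probability at most $2e^{-cN}$. A union bound over a net of sparse vectors gives $\|P_SJ^jP_S\|\le\varepsilon$ for all coordinate projections $P_S$ with $|S|/N$ small enough.

Write $B_j=d_j+E_j+E_j'$, where $\|E_j'\|\le\sqrt\delta$, $\|E_j\|\le1$, and all $E_j$ are supported on one set of at most $\ell\delta N$ coordinates. Expand the product. The terms containing an $E'_j$, or two of the $E_j$, are arbitrarily small when $\delta$ is small. Each of the other $n+1$ terms has norm at most $Cn^2\prod(\gamma+\beta d_j)$. ∎

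The next quantity will measure the mean-square growth of tangent vectors. Let $W$ be a positive semidefinite kernel with $0\le W\le1$. For $\ell=t-s\ge0$ put
$$\Gamma_W(s,t)=\sum_{n=0}^\ell\Gamma^{(n)},\qquad\Gamma^{(n)}=\beta^{2n}\gamma^{2(\ell-n)}\sum_{I,I'}\prod_{j=1}^nW(i_j,i_j').$$
Here $I=\{i_1<\dots<i_n\}$ and $I'=\{i'_1<\dots<i'_n\}$ run over the $n$-element subsets of $\{s,\dots,t-1\}$.

**Lemma 7.**

(i) $\Gamma_W$ is increasing in the entries of $W$, and $\Gamma_W(s,t)\ge\Gamma_W(s,r)\Gamma_W(r,t)$. If $W\ge d\otimes d$ with $d\ge0$, then
$$\Gamma_W(s,t)\ge\frac1{\ell+1}\prod_{s\le r<t}(\gamma+\beta d_r)^2.$$

(ii) $\Gamma_W(s,t)=B_s(t,t)$, where $B_s$ is the kernel supported on $[s,\infty)^2$ that solves $B_s=e_s\otimes e_s+\beta^2\mathcal R(W\circ B_s)\mathcal R^\top$.

(iii) Let $b_r,\eta_r$ be vectors in a Hilbert space with $\|b_{r+1}-\gamma b_r-\beta\eta_r\|\le\varepsilon$ and $\operatorname{Gram}(\eta)\preceq W\circ\operatorname{Gram}(b)$. Then
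$$\|b_t\|\le\sqrt{(\ell+1)\Gamma_W(s,t)}\,\|b_s\|+\ell(1+\beta)^\ell\varepsilon.$$

*Proof.* Part (i) follows by discarding nonnegative terms and by Cauchy–Schwarz in $n$. Part (ii) follows by iterating the equation.

For (iii), write $W$ as the Gram kernel of vectors $d_r$. The hypothesis says that there is a contraction $V$ with $V(d_r\otimes b_r)=\eta_r$. Put $L_r=V(d_r\otimes\cdot)$, so that $\|L_r\|\le1$. Then $b_t$ is within $\ell(1+\beta)^\ell\varepsilon$ of $(\gamma+\beta L_{t-1})\cdots(\gamma+\beta L_s)b_s$. The part of degree $n$ of this vector is the image of
$$\beta^n\gamma^{\ell-n}\sum_Id_{i_n}\otimes\dots\otimes d_{i_1}\otimes b_s$$
under a contraction. Its norm is thus at most $\sqrt{\Gamma^{(n)}}\|b_s\|$. Sum over $n$. ∎

## 3. Two estimates valid from every initial state

### 3.1 Gaussian fluctuations

A *program of size $L$* consists of functions $f_{k,i}:\mathbb R^L\times\mathbb R^{k-1}\to\mathbb R$ and tests $\psi_i:\mathbb R^{2L}\to\mathbb R$, for $k\le L$ and $i\le N$. All are $L$-Lipschitz and bounded by $L$. With independent standard Gaussian vectors $\xi^i\in\mathbb R^L$, its *run* is
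$$u_{k,i}=f_{k,i}(\xi^i,h_{1,i},\dots,h_{k-1,i}),\qquad h_k=Ju_k.$$
Its *Gaussian model* consists of vectors $m_k\in\mathbb R^N$ and a centred Gaussian vector $G\in\mathbb R^L$, independent of a standard Gaussian $\xi\in\mathbb R^L$. They are defined recursively by
$$F_{k,i}=f_{k,i}\big(\xi,((Jm_l)_i+G_l)_{l<k}\big),\qquad m_{k,i}=\mathbb EF_{k,i},\qquad\mathbb EG_kG_l=\frac{\beta^2}N\sum_i\operatorname{Cov}(F_{k,i},F_{l,i}).$$
Put $z^i=(h_{k,i}-(Jm_k)_i)_{k\le L}$ and
$$\mathcal E=\mathcal W_2\Big(\frac1N\sum_i\delta_{(\xi^i,z^i)},\operatorname{Law}(\xi,G)\Big)+\Big|\frac1N\sum_i\big(\psi_i(\xi^i,z^i)-\mathbb E\psi_i(\xi,G)\big)\Big|.$$

**Lemma 8.** For all $L,\varepsilon$ there is $c>0$ such that, almost surely for large $N$, every program of size $L$ satisfies $\mathbb P(\mathcal E>\varepsilon)\le e^{-cN}$.

In particular, the program may be chosen after seeing $J$.

*Proof.* Call a program *centred* if all $m_k$ vanish. This property does not involve $J$. Replacing $f_{k,i}(\xi,z)$ by $f_{k,i}(\xi,(Jm)_i+z)-m_{k,i}$ reduces the lemma to centred programs, bounded by $2L$.

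*One program.* Take a deterministic sequence of centred programs, and in this step average over $J$ as well. We use Gaussian conditioning, as in [Bo]. Choose orthonormal vectors $o_1,o_2,\dots$ successively, so that $u_k\in\operatorname{span}(o_1,\dots,o_k)$. Each $o_k$ is determined by the noise and by $Jo_1,\dots,Jo_{k-1}$. Hence the $\zeta_k=Jo_k/\beta$ are independent standard Gaussian vectors, independent of the noise. Moreover $h_k=\sum_{l\le k}M_{kl}\zeta_l$, where $MM^\top=\beta^2\operatorname{Gram}(u)$.

The law of large numbers for the variables $(\xi^i,M\zeta^i)$ holds uniformly over bounded matrices $M$, by Lipschitz continuity and a finite net. By induction on the size of the upper left block, $MM^\top-\operatorname{Cov}G\to0$ in probability. Hence $\mathcal E\to0$ in probability, and in mean because it is bounded in $L^2$.

Apply the same argument to two runs $u,u'$ with the same $J$ and independent noises. Their joint Gaussian model is a pair of independent copies. Since the program is centred, $\langle u_k,u_k'\rangle\to0$.

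The sequence of programs was arbitrary. So there is $\delta_N\to0$ such that each centred program has a set $\mathcal G$ of matrices, of probability at least $1/2$, on which
$$\mathbb E\mathcal E\le\delta_N,\qquad\mathbb E\langle u_k,u_k'\rangle^2\le\delta_N^2\quad(k\le L).$$

*Perturbing the matrix.* Let $J=J'+\Delta$ with $J'\in\mathcal G$ and Frobenius norm $\|\Delta\|_F\le\rho$. Let $u_k$ be the run with $J'$, and put $\Theta=N^{-1}\mathbb Eu_ku_k^\top$. Then $\|\Theta\|^2\le\operatorname{tr}\Theta^2=\mathbb E\langle u_k,u_k'\rangle^2$, so
$$\mathbb E\|\Delta u_k\|^2=\operatorname{tr}(\Delta^\top\Delta\,\Theta)\le\rho^2\delta_N.$$
By induction on $k$, the runs with $J$ and $J'$ differ by $o(1)$ in mean. Thus $\mathbb E\mathcal E=o(1)$ for $J$ too. By Gaussian isoperimetry, $J$ is farther than $\rho$ from $\mathcal G$ with probability at most $e^{-N\rho^2/2\beta^2}$.

*All programs.* Functions with a given bound and Lipschitz constant form a compact set for the norm $\sup_y|f(y)|/(1+|y|)$. For the maximum of these norms over $k$ and $i$, the centred programs therefore have a $\delta$-net of at most $e^{C(\delta)N}$ centred programs. The run, the Gaussian model and hence $\mathbb E\mathcal E$ are continuous in this distance, uniformly in $N$.

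Choose $\delta$ small and then $\rho$ large. A union bound and Borel–Cantelli give $\mathbb E\mathcal E\le\varepsilon/2$ for all centred programs. Finally, $\mathcal E$ is $C_LN^{-1/2}$-Lipschitz in the noise for the Euclidean norm, so Gaussian concentration completes the proof. ∎

Apply the lemma to (1), with $x_0$ deterministic. On bounded time intervals, $x_{t,i}$ is then described by $a_{t,i}+Y_t$, where $a_0=x_0$, $Y_0=0$, and
$$\begin{gathered}a_{t+1}=\gamma a_t+J\phi_{v_t}(a_t),\qquad Y_{t+1}=\gamma Y_t+G_t+\sigma\xi_{t+1},\qquad v_t=\mathbb EY_t^2,\\ \mathbb EG_tG_s=\frac{\beta^2}N\sum_i\operatorname{Cov}\big(\phi(a_{t,i}+Y_t),\phi(a_{s,i}+Y_s)\big).\end{gathered}\tag{5}$$
Equations of this kind were proposed for the asymmetric kinetic Ising model by Mézard and Sakellariou [MeS]. Using tests $\pm\phi(x_{t,i})$ with arbitrary signs, we also get $\|\mathbb Ex_t-a_t\|\to0$ for fixed $t$, uniformly in $x_0$.

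Let $Q$ be the covariance of $Y$. By (4) and induction, $Q\ge0$. Also $v_t\le\bar v:=g^2+\sigma^2/(1-\gamma^2)$.

Put $W(t,s)=\langle\phi_{v_t}'(a_t),\phi_{v_s}'(a_s)\rangle$. Each term of (4) gives a positive semidefinite kernel, so
$$Q\succeq\sigma^2\sum_{s\ge1}e_s\otimes e_s+\beta^2\mathcal R(W\circ Q)\mathcal R^\top.$$
Iterating this with the Schur product theorem and Lemma 7(ii) gives the *stability bound*
$$\sum_{s=1}^t\Gamma_W(s,t)\le\bar v/\sigma^2.\tag{6}$$

### 3.2 An entropy inequality

Given $b\in\mathbb R^N$ and $r_0,\dots,r_{T-1}\ge0$, consider the auxiliary network
$$x_0'=b+\sigma\xi_0,\qquad H_t=J\phi_{r_t}(x_t')+\sigma\xi_{t+1},\qquad x_{t+1}'=\gamma x_t'+H_t.\tag{7}$$
Put $H^i=(H_{t,i})_{t<T}$ and $\Sigma^N(t,s)=\sigma^2\delta_{ts}+\beta^2\langle\phi_{r_t}(x_t'),\phi_{r_s}(x_s')\rangle$.

**Lemma 9.** Almost surely, the following holds for all $T$, $r$, $\eta>0$ and $\theta\in\mathbb R^T$, and for arbitrary vectors $b=b^N$ along any subsequence. Suppose that, in probability, the empirical law of the $H^i$ tends to $m$ and $\Sigma^N\to\Sigma$. Suppose also that $\mathbb P(\|b-\sum_t\theta_tH_t\|\le\eta)\to1$. Then
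$$\operatorname{KL}\big(m\,|\,\mathcal N(0,\Sigma)\big)\le\frac\eta\sigma+\frac{\eta^2}{2\sigma^2}.$$

*Proof.* Write $p_\Sigma$ for a centred Gaussian density, and $p_J(H\mid x_0')$ for the conditional density of $H$. The pair $(x_0',H)$ determines the whole path. Averaging over the rows of $J$ gives the annealed density, as in [MS, FM]:
$$E_J\,p_J(H\mid x_0')=\prod_ip_{\Sigma^N}(H^i).$$
Fix a bounded Lipschitz function $\psi$, a matrix $\Sigma'\succ0$ and $\varepsilon>0$. Let $\mathcal A$ be the set of paths for which $p_{\Sigma^N}\le e^\varepsilon p_{\Sigma'}$ everywhere. Define
$$I_N=\int_{\mathcal A}\prod_i\Big[p_{\sigma^2}(x_{0,i}'-\theta\cdot H^i)\,e^{\psi(H^i)}\Big]\,p_J(H\mid x_0')\,dx_0'\,dH.$$
This quantity does not involve $b$. Average over $J$, use the definition of $\mathcal A$, and integrate out $x_0'$. This gives $E_JI_N\le(e^\varepsilon\int e^\psi p_{\Sigma'})^N$. By Markov's inequality and Borel–Cantelli,
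$$\limsup N^{-1}\log I_N\le\varepsilon+\log\int e^\psi p_{\Sigma'}.\tag{8}$$
Almost surely this holds for all rational $r,\theta,\Sigma',\varepsilon$, and for all $\psi$ in a countable dense family of compactly supported Lipschitz functions.

On the other hand, inserting the density of $x_0'$ in (7) gives
$$I_N=\mathbb E\,1_{\mathcal A}\exp\Big(\sum_i\psi(H^i)+\frac N{2\sigma^2}\Big[\|\sigma\xi_0\|^2-\Big\|\sigma\xi_0+b-\sum_t\theta_tH_t\Big\|^2\Big]\Big).$$
If $\Sigma'\succ\Sigma$ is close to $\Sigma$, then $\mathcal A$ contains every path with $\Sigma^N$ near $\Sigma$. Hence
$$\liminf N^{-1}\log I_N\ge\int\psi\,dm-\frac\eta\sigma-\frac{\eta^2}{2\sigma^2}.$$
Replacing $r$ and $\theta$ by nearby rationals changes this bound arbitrarily little, because $\|J\|\le3\beta$. Compare with (8), let $\varepsilon\to0$ and $\Sigma'\to\Sigma$, and apply the Donsker–Varadhan formula. ∎

## 4. The network forgets its initial state

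**Proposition 10.** Almost surely, for all $R,\varepsilon>0$ there is $T$ such that, for all large $N$ and all $\|x_0\|\le R$, the solution of (5) satisfies $\min_{1\le t\le T}\|a_t\|\le\varepsilon$.

*Proof.* Fix an array for which Lemmas 8 and 9 hold, and suppose that the claim fails. Along a subsequence there are then initial states with $\liminf_N\|a_t\|\ge\varepsilon$ for every $t\ge1$. Since $\|a_t\|\le R+3g$, we may assume that $Q$ and the empirical law of $(a_{t,i})_{t\ge0}$ converge.

Fix an idempotent ultrafilter on the positive integers (see [Be]), and write $\operatorname{Lim}$ for limits along it. It is nonprincipal, and
$$\operatorname{Lim}_nz_n=\operatorname{Lim}_n\operatorname{Lim}_mz_{n+m}$$
in every compact Hausdorff space.

Shift the limiting objects by $n$ time steps and take $\operatorname{Lim}_n$. This gives a process $(A_t)_{t\in\mathbb Z}$, bounded in $L^2$, and an independent centred Gaussian process $Y$, whose variances we again call $v_t$. Let $\mu$ be the law of $X=A+Y$, and let $\vartheta$ be the time shift. By idempotence,
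$$\operatorname{Lim}_n\vartheta^n\mu=\mu.\tag{9}$$
By Lemma 8, each finite-dimensional marginal of $\mu$ is a limit of empirical laws of typical trajectory segments of (1).

It suffices to prove $A=0$. Indeed,
$$\|a_n\|\le\gamma^nR+3\beta\sum_{j<n}\gamma^j\|\phi_{v_{n-1-j}}(a_{n-1-j})\|.$$
Since $\phi$ is bounded, $A=0$ would give $\operatorname{Lim}_n\limsup_N\|a_n\|=0$, a contradiction.

**Step 1: absolute continuity.** Put
$$\Sigma(t,s)=\sigma^2\delta_{ts}+\beta^2\mathbb E_\mu\phi(X_t)\phi(X_s),\qquad K=\mathcal R\Sigma\mathcal R^\top,\qquad\nu=\mathcal N(0,K).$$
Apply Lemma 9 to the network started at time 1, with $b=a_1$, $r=0$, $\theta=0$ and $\eta=R+3g$. The resulting bound does not depend on $T$. By lower semicontinuity it passes to the limit of the time shifts, on every finite window. Since $X$ is the image under $\mathcal R$ of $(X_{t+1}-\gamma X_t)_t$, we get $\operatorname{KL}(\mu\,|\,\nu)<\infty$. Let $f=d\mu/d\nu$.

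**Step 2: only a recurrent part can be non-Gaussian.** By (9), $\operatorname{Lim}_nK(t+n,s+n)=K(t,s)$. So the weak limits $PX_t=\operatorname{Lim}_nX_{t+n}$ define a contraction $P$ on the Gaussian space spanned by $X$ in $L^2(\nu)$. Idempotence gives $P^2=P$, so $P$ is an orthogonal projection.

Put $\hat A_t=PX_t$ and $\hat Y_t=X_t-\hat A_t$. These processes are independent under $\nu$. Let $\hat Q$ be the covariance of $\hat Y$, and put $\hat v_t=\hat Q(t,t)$ and $\hat m_t=\phi_{\hat v_t}(\hat A_t)$.

Under $\nu$, the Gaussian pair $(\vartheta^nX,X)$ tends in law to $(\hat A+\hat Y',\hat A+\hat Y)$, where $\hat Y'$ is an independent copy of $\hat Y$. Thus, for bounded continuous $\Phi$ depending on finitely many coordinates,
$$\operatorname{Lim}_n\Phi(\vartheta^nX)=\mathbb E_\nu[\Phi\mid\hat A]\quad\text{weak-* in }L^\infty(\nu).\tag{10}$$
Test this against $f$ and use (9). We obtain $\mathbb E_\nu[\Phi f]=\mathbb E_\nu\big[\Phi\,\mathbb E_\nu[f\mid\hat A]\big]$, so $f$ is a function of $\hat A$. Hence, under $\mu$ too, $\hat Y$ is centred Gaussian with covariance $\hat Q$ and is independent of $\hat A$.

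By (10), $\operatorname{Lim}_n\Sigma(t+n,s)=\beta^2\mathbb E_\mu\hat m_t\hat m_s$. Also $\operatorname{Lim}_nK(t+n,s)=(K-\hat Q)(t,s)$. Subtracting this limit from $K=\mathcal R\Sigma\mathcal R^\top$ and using (4), we find $\hat Q=\Psi(\hat Q)$, where
$$\Psi(B)=\mathcal R\big(\sigma^2I+\beta^2F(B)\big)\mathcal R^\top,\qquad F(B)(t,s)=\sum_{k\ge1}\frac{B(t,s)^k}{k!}\,\mathbb E_\mu\big[\phi_{\hat v_t}^{(k)}(\hat A_t)\phi_{\hat v_s}^{(k)}(\hat A_s)\big].$$
The map $F$ is defined, and entrywise increasing, for $|B(t,s)|\le\sqrt{\hat v_t\hat v_s}$. By the Schur product theorem it also preserves $\preceq$ on positive semidefinite kernels.

**Step 3: realizing $\hat A$ in the network.** We claim that along a further subsequence there are vectors $\hat a_t\in\mathbb R^N$, of uniformly bounded norm, whose joint empirical law tends to the $\mu$-law of $\hat A$, and which satisfy
$$\|\hat a_{t+1}-\gamma\hat a_t-J\phi_{\hat v_t}(\hat a_t)\|\to0\qquad(t\in\mathbb Z).\tag{11}$$
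Fix a finite set of times $t$. In $L^2(\nu)$, the weak limits of $X_{t+n}$ and $\phi(X_{t+n})$ are $\hat A_t$ and $\hat m_t$. Mazur's lemma gives finitely supported convex weights $c_n$ for which
$$\sum_nc_nX_{t+n}-\hat A_t\qquad\text{and}\qquad\sum_nc_n\phi(X_{t+n})-\hat m_t$$
are arbitrarily small in $L^2(\nu)$, and hence in $\mu$-probability. By adjoining an orthonormal sequence, we can also make $\sum c_n^2$ arbitrarily small.

Take a typical trajectory segment $(x_{t_0+t})$ whose empirical law approximates $\mu$, and set $\hat a_t=\sum c_nx_{t_0+t+n}$. The vector in (11) equals
$$J\Big(\sum_nc_n\phi(x_{t_0+t+n})-\phi_{\hat v_t}(\hat a_t)\Big)+\sigma\sum_nc_n\xi_{t_0+t+n+1},$$
which is small. The norms are bounded by (3). A diagonal argument proves the claim.

**Step 4: restarting with fresh noise.** The kernels $\Psi^n(0)$ have nonnegative entries. They increase in the order $\preceq$ and are bounded by $\hat Q$. Their limit $Q^-$ satisfies $Q^-=\Psi(Q^-)$, $Q^-\ge0$ and $Q^-\preceq\hat Q$.

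Define a covariance $Q'$, supported on $[0,\infty)^2$, by the causal recursion
$$Q'=\sigma^2\sum_{s\ge0}e_s\otimes e_s+\beta^2\mathcal RF(Q')\mathcal R^\top.$$
By induction on time, $Q'$ is well defined and $0\le Q'\le Q^-$. In particular $r_t:=\hat v_t-Q'(t,t)\ge0$.

Run (7) with these $r_t$, with $b=\hat a_0$, and with fresh noise. Smoothing $\phi_{r_t}$ by a Gaussian of variance $Q'(t,t)$ gives exactly $\phi_{\hat v_t}$. By (11) and induction, the Gaussian model of this run has mean $\hat a_t+o(1)$ and covariance $Q'+o(1)$.

By Lemma 8, the empirical law of $x'$ therefore tends to that of $\hat A+Y'$, where $Y'\sim\mathcal N(0,Q')$ is independent of $\hat A$. Moreover,
$$\Sigma^N\to\Sigma':=\sigma^2I+\beta^2F(Q')+\beta^2\mathbb E_\mu[\hat m\otimes\hat m].$$

**Step 5: the future reveals the initial state.** Weakly in $L^2(\nu)$ we have $\operatorname{Lim}_n\hat Y_n=0$. We also have $\operatorname{Lim}_n\hat m_{t+n}=\hat m_t$, by conditioning (10) on $\hat A$.

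For convex weights $c_n$ on the positive integers, (11) gives
$$\limsup_N\Big\|\hat a_0-\sum_nc_n\hat a_n\Big\|\le3\beta\sum_{j\ge0}\gamma^j\Big\|\hat m_{-1-j}-\sum_nc_n\hat m_{n-1-j}\Big\|_{L^2(\mu)}.$$
Since $Q'\le Q^-\preceq\hat Q$, we also have, in probability,
$$\Big\|\sum_nc_n(x_n'-\hat a_n)\Big\|^2\to\sum_{n,n'}c_nc_{n'}Q'(n,n')\le\Big\|\sum_nc_n\hat Y_n\Big\|_2^2.$$
By Mazur's lemma, one choice of weights makes both right-hand sides and $\sum c_n\gamma^n$ as small as we wish. Then $\hat a_0$ is close to $\sum c_n(x_n'-\gamma^nx_0')$, which is a linear combination of the $H_t$.

So Lemma 9 applies with arbitrarily small $\eta$, for all large $T$. Relative entropy increases with $T$, so it vanishes for every $T$. The limit law of $H$ is therefore $\mathcal N(0,\Sigma')$.

Dividing characteristic functions shows that $(\hat A_{t+1}-\gamma\hat A_t)_{t\ge0}$ is centred Gaussian under $\mu$, with covariance $\beta^2\mathbb E_\mu[\hat m\otimes\hat m]$. The restart could have been made at any time, so this holds on all of $\mathbb Z$. Together with Step 2, it gives $\mu=\nu$.

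**Step 6: a Gaussian mean must vanish.** Return to $X=A+Y$. Both $X$ and $Y$ are centred Gaussian, so $A$ is too. By (5), the variables $\eta_t=(A_{t+1}-\gamma A_t)/\beta$ have covariance $\mathbb E\phi_{v_t}(A_t)\phi_{v_s}(A_s)$.

Because $\phi_v$ is odd, the Gaussian Poincaré inequality gives
$$\operatorname{Gram}(\eta)\preceq W\circ\operatorname{Gram}(A),\qquad W(t,s)=\mathbb E\phi_{v_t}'(A_t)\phi_{v_s}'(A_s).$$
By Lemma 7(iii),
$$\frac{\mathbb EA_t^2}{t-s+1}\le C\,\Gamma_W(s,t)\qquad(s\le t).$$
The right side is summable in $s$, by the limit of (6). Since the harmonic series diverges, $A_t=0$. ∎

**Proof of Theorem 3.** We first show that a small mean decays exponentially. Put
$$d_t=\phi_{v_t}'(0)\ge\phi'_{\bar v}(0)>0,\qquad\Pi(r,t)=\prod_{r\le j<t}(\gamma+\beta d_j).$$
Choose $\ell_0$ with $\frac14\sum_{j=1}^{\ell_0}(j+1)^{-1}>\bar v/\sigma^2+1$.

Fix $\ell$, and suppose that $\|a_s\|\le\varepsilon$ for some $s\ge1$. On $[s,s+\ell]$ we have $\|a_t\|\le(1+3\beta)^\ell\varepsilon$, so the kernel $W$ in (6) is close to $d\otimes d$. For small $\varepsilon$, (6) and Lemma 7(i) give
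$$\sum_{r=s}^t\frac{\Pi(r,t)^2}{t-r+1}\le\frac{\bar v}{\sigma^2}+1\qquad(s\le t\le s+\ell).$$
Hence every $t\in[s+\ell_0,s+\ell]$ has some $r\in[t-\ell_0,t)$ with $\Pi(r,t)\le1/2$. Tiling the interval backwards gives $\Pi(s,s+\ell)\le C2^{-\ell/\ell_0}$.

Now $a_{t+1}=(\gamma+JB_t)a_t$, where $B_t=\operatorname{diag}(\phi_{v_t}(a_{t,i})/a_{t,i})$ and $\|B_t-d_t\|_2\le\|a_t\|$. Choose $\ell$ large and then $\varepsilon$ small. Lemma 6 gives $\|a_{s+\ell}\|\le\|a_s\|/2$. With Proposition 10 we conclude that, for all large $N$,
$$\|a_t\|\le Ce^{-ct}\qquad\text{for all }t\ge0,\ \|x_0\|\le R.\tag{12}$$
By (5), (12) and compactness, uniformly in such $N$ and $x_0$,
$$Q(t+\cdot,t+\cdot)\ \text{approaches }\mathcal S\text{ in the product topology as }t\to\infty.\tag{13}$$

Finally, apply the Markov property $t$ steps before the time of interest. By (3), the state there is bounded in $L^2$ and lies in a fixed ball with probability tending to one. Apply Lemma 8 from that state. Then (12) gives (a). Letting $N\to\infty$ and then $t\to\infty$, (12) and (13) give (b). ∎

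## 5. Proof of Theorem 4

The chain is now stationary. Put $\kappa=k\log(eN/k)$, which is at least each of $k$, $\log N$ and $\log\binom Nk$. With $f(T)=\mathbb E\log\|\wedge^kU_{0,T}\|$, we shall prove that for large $N$,
$$f(T+2+T')\ge f(T)+f(T')-C\kappa\qquad\text{for all }T,T'\ge1.\tag{14}$$
Iterating gives
$$\frac{f(T)-C\kappa}{T+2}\le\sum_{i\le k}\lambda_i\le\frac{f(T)}T.$$
Since $f(T)\le kT\log(1+3\beta)$, the theorem follows.

**Minors of $J$.** Let $J_0$ be a $k\times k$ block of $J$, and let $B$ be a fixed matrix. Write $|\det(J_0+B)|$ as the product of the distances from each row to the span of the preceding rows. A shifted standard Gaussian vector in dimension $j$ has Euclidean norm with $(-1/2)$-moment at most $Cj^{-1/4}$. Therefore
$$E_J|\det(J_0+B)|^{-1/2}\le C^k(N^k/k!)^{1/4}\le e^{C\kappa}.$$
A minor of $J^{-1}$ is the reciprocal of the determinant of a Schur complement. Conditionally on the other entries, that complement has the form $J_0+B$. Markov's inequality and a union bound now show that, almost surely for large $N$ and all $k$,
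$$\min_{|S|=|S'|=k}|\det J_{S,S'}|\ge e^{-C\kappa},\qquad\|\wedge^kJ^{-1}\|\le e^{C\kappa}.\tag{15}$$

**Averaging a determinant.** We use fractional moments, in the spirit of [AM]. Let $\omega(dy)=\frac12\phi'(y)\,dy$, a probability measure. The substitution $u=\tanh y$ gives
$$\sup_b\int|\phi'(y)-b|^{-1/4}\omega(dy)=\sup_b\frac12\int_{-1}^1|1-u^2-b|^{-1/4}du<\infty.$$
Suppose that $\Delta$ is affine in each of $\phi'(y_1),\dots,\phi'(y_n)$, and that their product has coefficient $\Delta_0$. Integrating one variable at a time gives
$$\int|\Delta|^{-1/4}d\omega^{\otimes n}\le C^n|\Delta_0|^{-1/4}.\tag{16}$$

The density of $\pi_J$ is at most $C^N$, and $\phi'(y)\ge e^{-2|y|}$. So (15) and (16) give
$$\mathbb E\big[|\det(\gamma+JD_0)|^{-1/4}e^{-2N\|x_0\|}\big]\le e^{CN}.$$
Together with (3), this shows that for each $T$,
$$N^{-1}\log|\det U_{0,T}|\ \text{ is bounded in }L^2\text{, uniformly in large }N.\tag{17}$$
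In particular $f$ is finite.

**Joining two blocks.** Let $B_-=U_{1-T,1}$ and $B_+=U_{3,3+T'}$. Both are measurable with respect to $\mathcal F=\sigma(x_t:t\ne1,2)$. Choose largest minors of $B_-$ and $B_+J$. By (15), this gives $\mathcal F$-measurable sets $I,I',S,S'$ of size $k$ with
$$|\det(B_-)_{S',I}|\ge e^{-C\kappa}\|\wedge^kB_-\|,\qquad|\det(B_+J)_{I',S}|\ge e^{-C\kappa}\|\wedge^kB_+\|.$$
Consider the minor
$$\Delta=\det\big(B_+(\gamma+JD_2)(\gamma+JD_1)B_-\big)_{I',I}.$$
It is affine in each entry of $D_1$ and $D_2$, because each entry enters through a matrix of rank one. It has degree at most $k$ in $D_1$ and at most $k$ in $D_2$.

Regard $\Delta$ as a function of $y=((x_{1,i})_{i\in S'},(x_{2,i})_{i\in S})\in\mathbb R^{2k}$. By Cauchy–Binet, its top coefficient is
$$\Delta_0=\det(B_+J)_{I',S}\,\det J_{S,S'}\,\det(B_-)_{S',I},$$
whatever the other coordinates are. Thus $|\Delta_0|\ge e^{-C\kappa}\|\wedge^kB_+\|\,\|\wedge^kB_-\|$.

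Let $\varrho$ be the conditional density of $y$, given $\mathcal F$ and the other coordinates of $x_1,x_2$. By (16) and the Donsker–Varadhan inequality,
$$\mathbb E\log|\Delta_0/\Delta|\le Ck+4\,\mathbb E\operatorname{KL}(\varrho\,|\,\omega^{\otimes2k}).$$
The Euclidean logarithmic Sobolev inequality gives $\int\varrho\log\varrho\le\frac12\int|\nabla\log\varrho|^2\varrho$. Hence
$$\mathbb E\operatorname{KL}(\varrho\,|\,\omega^{\otimes2k})\le\tfrac12\mathbb E|\nabla\log\varrho(y)|^2+2\,\mathbb E\sum_j|y_j|+Ck.$$

The entries of $\nabla\log\varrho$ are $2k$ of the $2N$ variables
$$\zeta_{t,i}=\sigma^{-1}\big((\gamma+JD_t)^\top\xi_{t+1}-\xi_t\big)_i,\qquad t=1,2.$$
Each satisfies $\mathbb Ee^{c\zeta_{t,i}^2}\le2$. By Jensen's inequality, the sum of the $2k$ largest squares has mean at most $(2k/c)\log(2N/k)\le C\kappa$.

For the second term put $M=\log(e/p)$. Theorem 3(b) and (3) give
$$\mathbb E\sum_j|y_j|\le2kM+2\,\mathbb E\sum_i(|x_{0,i}|-M)_+\le2kM+CNe^{-M}+o(N)\le C\kappa.$$
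These bounds do not depend on $T$ or $T'$. Since $\|\wedge^kU_{1-T,3+T'}\|\ge|\Delta|$, inequality (14) follows. ∎

## 6. Excluding outlying exponents

Theorem 4 concerns positive fractions of the spectrum. The top exponent needs a separate argument, because its tangent vector could be concentrated on few neurons.

**Proposition 11.** Put $\rho_*=\gamma+\beta\sup_{K\in\mathcal S}\|\phi'(\sqrt{K(0,0)}Z)\|_2$. Almost surely, $\limsup_N\lambda_1\le\log\rho_*$.

Since $K(0,0)\ge\sigma^2$ and $\phi'(y)$ decreases in $|y|$, this implies Theorem 1(a).

*Proof.* Fix $\rho_*<\rho_1<\rho$, and fix $R$ with $\pi_J(\|x\|>R)\to0$. Write $w_t=U_{0,t}w_0$. We shall find $C$, independent of $T$, such that for every $T$,
$$\sup_{\|x_0\|\le R,\ \|w_0\|=1}\mathbb P(\|w_T\|>C\rho^T)\to0.\tag{18}$$
This suffices. For an independent uniformly distributed unit vector $w_0$, the expectations of $\log\|U_{0,nT}w_0\|$ and $\log\|U_{0,nT}\|$ differ by at most a constant depending on $N$. Condition on the past at times $0,T,2T,\dots$, and use $\|U_{0,T}\|\le(1+3\beta)^T$ on the exceptional events. This gives $\lambda_1\le\log\rho+T^{-1}\log C+o(1)$.

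Fix $T$ and a small $\eta>0$. Below, $C_T$ does not depend on $\eta$ or on the truncation level $M$.

**Step 1: a truncated system.** Let $\chi$ be truncation to $[-M,M]$, and put $\bar\chi(z)=z-\chi(z)$. For deterministic vectors $r_t$ with $\|r_t\|\le C_T$, define
$$\tilde w_0=w_0,\qquad\tilde w_{t+1}=\gamma\tilde w_t+J\big(D_t\chi(\tilde w_t)+r_t\big).$$
Together with (1), this is a program whose size depends only on $T$ and $M$. Its Gaussian model describes $(x_{t,i},\tilde w_{t,i})$ by $(a_{t,i}+Y_t,\,b_{t,i}+V_t)$, with $(Y,V)$ jointly centred Gaussian. Put $s_t=\|V_t\|_2$. Then $b_0=w_0$, $s_0=0$, and
$$b_{t+1}=\gamma b_t+J(n_t+r_t),\qquad n_{t,i}=\mathbb E\big[\phi'(a_{t,i}+Y_t)\chi(b_{t,i}+V_t)\big],$$
$$s_{t+1}\le\gamma s_t+\beta\big(\|\phi'(Y_t)V_t\|_2+\|a_t\|s_t+\|b_t\|\big).$$
In particular $\|b_t\|+s_t\le C_T$.

Call $(M,r)$ *good* if, for each $t\le T$, the empirical law of $\tilde w_t-b_t$ is within $\eta$ of $\mathcal N(0,s_t^2)$ in $\mathcal W_2$. By Lemma 8, this fails with probability at most $e^{-c(M)N}$.

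**Step 2: guessing the large coordinates.** Choose levels $\eta^{-2}\le M_1<M_2<\cdots$ recursively. Consider the vectors of norm at most $C_T$ with at most $C_T^2N/M_{j+1}^2$ nonzero coordinates. Take $M_{j+1}$ so large that an $\eta$-net of these vectors yields at most $e^{c(M_j)N/2}$ tuples $(r_t)_{t<T}$.

Put $j_0=\lceil TC_T^2/\eta^2\rceil$. With probability tending to one, $(M_j,r)$ is good for all $j\le j_0$ and all tuples $r$ from the $j$-th net.

Since $\|w_t\|\le C_T$, every realization has an index $j\le j_0$ with
$$\sum_{t<T}\big\|w_t1_{\{M_j<|w_t|\le M_{j+1}\}}\big\|^2\le\eta^2.$$
With $M=M_j$, some tuple from the net then satisfies $\|r_t-D_t\bar\chi(w_t)\|\le2\eta$. Fix this good pair. By induction, $\|\tilde w_t-w_t\|\le C_T\eta$.

**Step 3: the recursion for the mean.** We have $|\bar\chi(b+z)-\bar\chi(b)|\le|z|$, and the left side vanishes unless $|b|$ or $|b+z|$ exceeds $M$. This happens at a fraction at most $C_T/M^2$ of the coordinates. As $\tilde w_t-b_t$ is within $\eta$ of a Gaussian law,
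$$\|\bar\chi(\tilde w_t)-\bar\chi(b_t)\|\le\eta+C_TM^{-1/2}\le C_T\eta.$$
So $r_t$ is within $C_T\eta$ of $D_t\bar\chi(b_t)$.

The same estimate in the Gaussian model lets us replace $\chi(b_{t,i}+V_t)$ by $\chi(b_{t,i})+V_t$ in $n_t$. Since $\phi'$ is even, $\mathbb E\phi'(Y_t)V_t=0$, and hence $|\mathbb E\phi'(a+Y_t)V_t|\le|a|s_t$. Therefore
$$\|n_t+r_t-B_tb_t\|\le\|a_t\|s_t+C_T\eta,\qquad B_tb_t:=\phi_{v_t}'(a_t)\chi(b_t)+D_t\bar\chi(b_t).$$
Here $B_t$ is diagonal with entries in $[0,1]$, and its $i$-th entry is $\phi_{v_t}'(a_{t,i})$ unless $|b_{t,i}|>M$. Thus $\|B_t-d_t\|_2\le\|a_t\|+C_T\eta$, where $d_t=\mathbb E\phi'(Y_t)$.

**Step 4: conclusion.** Write $V_t$ as a multiple of $Y_t$ plus an independent Gaussian variable. The variables $\phi'(Y_t)^2$ and $Y_t^2$ are negatively correlated, so
$$\|\phi'(Y_t)V_t\|_2\le\|\phi'(Y_t)\|_2\,s_t.$$
By (13), uniformly as $t\to\infty$,
$$\gamma+\beta d_t\le\gamma+\beta\|\phi'(Y_t)\|_2\le\rho_*+o(1).$$
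Apply Lemma 6 on blocks of a large fixed length. By (12), its hypothesis holds after a time independent of $T$, once $\eta$ is small. So any product of $n$ consecutive matrices $\gamma+JB_t$ has norm at most $C\rho_1^n$. We obtain
$$s_t\le C\sum_{j<t}\rho_1^{t-j}\|b_j\|,\qquad\|b_t\|\le C\rho_1^t+C\sum_{j<t}\rho_1^{t-j}\big(\|a_j\|s_j+C_T\eta\big).$$
Put $\Theta_t=\max_{j\le t}\rho^{-j}\|b_j\|$. Then $s_t\le C\rho^t\Theta_t$, and for small $\eta$,
$$\Theta_t\le C+C\sum_{j<t}\|a_j\|\Theta_j.$$
By (12) and Gronwall's inequality, $\Theta_T\le C$. Thus $\|w_T\|\le\|b_T\|+s_T+C_T\eta\le C\rho^T$, which is (18). ∎

## 7. Extensive chaos for $g>1$

Let $K\in\mathcal S$, and let $X$ be its Gaussian process. Put
$$d_t=\phi'(X_t),\qquad W(t,s)=\mathbb Ed_td_s,\qquad\mathsf U_T=(\gamma+\beta\mathsf c\,d_{T-1})\cdots(\gamma+\beta\mathsf c\,d_0),$$
where $\mathsf c$ is circular and free from $X$. The following is a Haagerup-type inequality; compare [KS].

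**Lemma 12.** For $T\ge1$, we have $\tau|\mathsf U_T|^2=\Gamma_W(0,T)$ and $\tau|\mathsf U_T|^4\le CT^4\,\Gamma_W(0,T)^2$.

*Proof.* Use the Fock space model [Sh]. There $\mathsf c=l_1+l_2^*$, and $\tau$ is the state of a vector $\Omega$. For bounded functions $a$ of $X$,
$$l_i^*al_j=\delta_{ij}\,\mathbb Ea,\qquad l_i^*a\Omega=0.$$
Let $L_{s,t}$ and $R_{s,t}$ be the ordered products over $s\le r<t$ of $\gamma+\beta l_1d_r$ and of $\gamma+\beta l_2^*d_r$. Since $l_2^*al_1=0$,
$$\mathsf U_T=L_{0,T}+\sum_{s<T}L_{s+1,T}\,\beta l_2^*d_s\,R_{0,s}.$$
So $\mathsf U_T\Omega=L_{0,T}\Omega$, whose squared norm is $\Gamma_W(0,T)$.

On an interval of length $\ell$, the parts of degree $n\ge1$ satisfy
$$R^{(n)}R^{(n)*}=\Gamma^{(n)},\qquad L^{(n)*}L^{(n)}=\beta^{2n}\gamma^{2(\ell-n)}\sum_{I,I'}d_{i_1}d_{i_1'}\prod_{j\ge2}W(i_j,i_j').$$
By Jensen's inequality, $W\ge e^{-4\sqrt{\bar v}}$, so the last expression is at most $C\Gamma^{(n)}$. Hence $\|L_{s,t}\|$ and $\|R_{s,t}\|$ are at most $C\sqrt{T\,\Gamma_W(s,t)}$.

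Since $\Gamma_W(s,s+1)$ is bounded below, Lemma 7(i) gives $\|\mathsf U_T\|\le CT^2\sqrt{\Gamma_W(0,T)}$. Finally, $\tau|\mathsf U_T|^4\le\|\mathsf U_T\|^2\,\tau|\mathsf U_T|^2$. ∎

**Lemma 13.** If $g>1$, there are $\sigma_0,c_0>0$ such that $\Gamma_W(0,T)\ge c_0e^{c_0T}$ for all $\sigma\le\sigma_0$, $K\in\mathcal S$ and $T\ge0$.

*Proof.* Assume $\sigma\le1$. The constants in this proof do not depend on $\sigma$. Put $q_t=K(t,t)$, so that $\sigma^2\le q_t\le\bar q:=g^2+(1-\gamma^2)^{-1}$.

Put $\alpha_k(t)=\mathbb E\phi^{(k)}(X_t)$. Mehler's formula gives $\mathbb E\phi(X_t)\phi(X_s)=(W_0\circ K)(t,s)$, where
$$W_0=\sum_{k\text{ odd}}\frac{(\alpha_k\otimes\alpha_k)\circ K^{\circ(k-1)}}{k!},\qquad\text{while}\qquad W=\sum_{k\text{ odd}}\frac{(\alpha_k\otimes\alpha_k)\circ K^{\circ(k-1)}}{(k-1)!}.$$
The Fourier transform of $\phi'=\operatorname{sech}^2$ is positive. So for odd $k$, the number $\alpha_k(t)$ is nonzero with sign $(-1)^{(k-1)/2}$. Every term in both series therefore has nonnegative entries.

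*The variance stays away from zero.* In $K=\mathcal R(\sigma^2I+\beta^2W_0\circ K)\mathcal R^\top$, discard the terms with one summation index below $s$ and the other at least $s$. Induction and Lemma 7(ii) then give
$$q_t\ge\Gamma_{W_0}(s,t)\,q_s\qquad(s\le t).\tag{19}$$
Since $W_0\ge\alpha_1\otimes\alpha_1$, we have in particular $q_{t+1}\ge c_1q_t$ for some $c_1\in(0,1]$.

Because $\gamma+\beta>1$, we can choose $q'>0$ and $\ell$ with $(\gamma+\beta\phi_{q'}'(0))^{2\ell}\ge3(\ell+1)$. Let $q_-=\inf_tq_t>0$, and choose $t$ with $q_t<2q_-$. If $q_-<c_1^\ell q'/2$, then $q_r\le q'$ on $[t-\ell,t]$. In that case (19) and Lemma 7(i) give $q_t\ge3q_-$, a contradiction. Hence $q_-\ge c_1^\ell q'/2$.

The terms with $k=3$ now show that $W\ge W_0+c_2I$ entrywise, for some $c_2>0$.

*The kernel $W_0$ is nearly critical.* Put $c_3=c_1^\ell q'/(8\bar q)$, and choose $n_0$ with
$$\beta^2c_2c_3\sum_{0\le n<n_0}\frac1{n+1}\ge2.$$
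By (2), we can realize $X$ so that $X_{t+1}=\gamma X_t+\beta\eta_t+\sigma\xi_{t+1}$ with $\operatorname{Gram}(\eta)=W_0\circ K$. Lemma 7(iii) gives
$$\sqrt{q_-}\le\sqrt{(n+1)\,\Gamma_{W_0}(s,s+n)\,\bar q}+n(1+\beta)^n\sigma.$$
For small $\sigma_0$, it follows that $\Gamma_{W_0}(s,s+n)\ge c_3/(n+1)$ for all $s$ and all $n<n_0$.

*Renewal.* Put $G_T=\Gamma_{W_0+c_2I}(0,T)\le\Gamma_W(0,T)$. Expand the products that define $G_T$, and split at the last factor $c_2I$. For $T\ge n_0$,
$$G_T\ge\beta^2c_2\sum_{r<T}G_r\,\Gamma_{W_0}(r+1,T)\ge2\min_{T-n_0\le r<T}G_r.$$
Since $G_r\ge c_3/n_0$ for $r<n_0$, we get $G_T\ge(c_3/n_0)\,2^{\lfloor T/n_0\rfloor}$. ∎

**Proof of Theorem 1(b).** Fix $\sigma\le\sigma_0$ and $T$, and run the stationary chain. Apply Theorem 3(b) and Lemma 5. With probability tending to one, the normalized traces of $|U_{0,T}|^2$ and $|U_{0,T}|^4$ are within $o(1)$ of the corresponding moments of $|\mathsf U_T|$, for some $K\in\mathcal S$.

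By Lemmas 12 and 13 and the Paley–Zygmund inequality, at least $k=\lceil c'T^{-4}N\rceil$ singular values of $U_{0,T}$ then exceed $\frac12(c_0e^{c_0T})^{1/2}$. Here $c'>0$ does not depend on $T$.

On the exceptional event, use $k^{-1}\log\|\wedge^kU_{0,T}\|\ge N^{-1}\log|\det U_{0,T}|$ and (17). Theorem 4 now gives
$$\liminf_N\frac1k\sum_{i\le k}\lambda_i\ge\frac{c_0}2-\frac{C\log(2T)}T.$$
Choose $T$ so that the right side is at least $c_0/3$. All exponents are at most $\log(1+3\beta)$, so a fixed positive fraction of the first $k$ exceed $c_0/4$. ∎

## 8. The limiting spectrum

Suppose first that $\mathcal S$ is a single point, with any $\gamma$. Let $s_T(u)$, $0<u<1$, be the decreasing quantile function of $|\mathsf U_T|$. By Theorem 3(b) and Lemma 5, the singular value distribution of $U_{0,T}$ converges in probability to the law of $|\mathsf U_T|$.

The singular values are bounded above. By (17), for $p<1$ the logarithm of the $\lceil pN\rceil$-th one is therefore bounded in $L^2$. Hence
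$$N^{-1}\,\mathbb E\log\|\wedge^{\lceil pN\rceil}U_{0,T}\|\to\int_0^p\log s_T(u)\,du.$$
By Theorem 4, both of the following limits exist, and
$$\lim_{N\to\infty}\frac1N\sum_{i\le\lceil pN\rceil}\lambda_i=\lim_{T\to\infty}\frac1T\int_0^p\log s_T(u)\,du\qquad(0<p<1).\tag{20}$$

**Proof of Theorem 2.** Let $\gamma=0$, and put $h(v)=\sigma^2+g^2\mathbb E\phi(\sqrt vZ)^2$. This function is bounded and increasing, and $h(v)/v$ is strictly decreasing. So $h$ has a unique fixed point $q$.

For $K\in\mathcal S$ we have $K(t+1,t+1)=h(K(t,t))$. The supremum and the infimum of the diagonal are thus fixed points, and $K(t,t)=q$. For $t\ne s$, (2) and (4) give
$$K(t+1,s+1)\le(1-\sigma^2/q)\,K(t,s).$$
Iterating from the remote past gives $K(t,s)=0$. Hence $\mathcal S=\{qI\}$.

Write $\mathsf c=\mathsf u|\mathsf c|$, with $\mathsf u$ a Haar unitary free from $|\mathsf c|$ and $X$. Then $\mathsf U_T$ is $\mathsf u^T$ times the ordered product of the elements $\mathsf u^{-t}(g|\mathsf c|d_t)\mathsf u^t$, and these elements are free. So $|\mathsf U_T|^2$ has law $m^{\boxtimes T}$, where $m$ has no atom at zero and has $S$-transform
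$$S_m(z)=\frac{S_{d^2}(z)}{g^2(1+z)}.$$
The free multiplicative law of large numbers [HM] states that the image of $m^{\boxtimes T}$ under $x\mapsto x^{1/T}$ converges weakly to the law whose $u$-quantile is $1/S_m(u-1)$. Thus $T^{-1}\log s_T(p)\to\Lambda(p):=-\frac12\log S_m(-p)$.

If $p=\mathbb E[d^2/(r+d^2)]$, the function $z\mapsto\mathbb E[zd^2/(1-zd^2)]$ takes the value $-p$ at $z=-1/r$. Therefore $S_{d^2}(-p)=(1-p)/(pr)$, and
$$\Lambda(p)=\tfrac12\log(g^2pr).$$
The functions $T^{-1}\log s_T$ are decreasing and uniformly bounded above. So the right side of (20) equals $\int_0^p\Lambda$. Since the $\lambda_i$ are ordered and $\Lambda$ is continuous, taking difference quotients gives $\lambda_{\lceil pN\rceil}\to\Lambda(p)$.

As $p\to0$ we have $r\to\infty$ and $pr\to\mathbb Ed^2$. Thus $\liminf_N\lambda_1\ge\frac12\log(g^2\mathbb Ed^2)$. Proposition 11 gives the matching upper bound. ∎
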